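\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{bbm}
\usepackage{mathrsfs}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\charfun}{\mathbbm 1}
\newcommand{\T}{\mathbb T}
\allowdisplaybreaks

\begin{document}
\title[Fourier and Walsh series along nested rectangles]{Multiple Fourier and Walsh series along nested rectangles:\\ Almost everywhere convergence in $L^p$, $1<p<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q_1\subset Q_2\subset\cdots$ be axis-parallel boxes that exhaust the frequencies of the $d$-dimensional trigonometric or Walsh system. By an argument from 1970, the partial sums $S_{Q_k}f$ converge almost everywhere if $f\in L^2$. That argument uses projections which are in general unbounded on $L^p$ for $p\neq2$.

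We prove that $f\mapsto\sup_k|S_{Q_k}f|$ is nevertheless bounded on $L^p$ for all $1<p<\infty$, uniformly in the boxes, and that almost everywhere convergence persists in $L(\log L)^{2d-1}\log\log\log L$. In particular, the square partial sums of the double Walsh series of $f\in L^p$ converge almost everywhere for every $p>1$. For a union of $m$ such sequences, the norm of the maximal operator grows at most like $\log^{d-1}m$, which is sharp for double trigonometric series.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $\T=[0,1)$ be the circle with Lebesgue measure $|\cdot|$. Let $(\chi_j)_{j\in\mathbb J}$ be either the trigonometric system, where $\chi_j(x)=e^{2\pi ijx}$ and $\mathbb J=\mathbb Z$, or the Walsh--Paley system, where $\mathbb J=\{0,1,2,\ldots\}$. For $j\in\mathbb J^d$ put $\chi_j=\chi_{j_1}\otimes\cdots\otimes\chi_{j_d}$. A \emph{box} is a product of $d$ nonempty finite intervals of $\mathbb J$. Given $f\in L^1(\T^d)$, a finite set $Q\subset\mathbb J^d$ and a family $\mathscr Q$ of boxes, we write
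\[
	S_Qf=\sum_{j\in Q}\langle f,\chi_j\rangle\chi_j,\qquad S^*_{\mathscr Q}f=\sup_{Q\in\mathscr Q}|S_Qf|.
\]
If $d=1$, the operator $S^*_{\mathscr Q}$ is bounded on $L^p$, $1<p<\infty$, for every family $\mathscr Q$. This is due to L.~Carleson \cite{Carleson} and R.~Hunt \cite{Hunt1968} in the trigonometric case, and to P.~Billard \cite{Billard} and P.~Sj\"olin \cite{Sjolin1969} in the Walsh case. If $d\geq2$, the family has to be restricted, since C.~Fefferman \cite{FeffermanDiv} found a continuous function whose rectangular Fourier sums diverge.

We call $\mathscr Q$ a \emph{chain} if it is totally ordered by inclusion. N.~Tevzadze \cite{Tevzadze} proved that double Fourier series of $L^2$-functions converge almost everywhere along any fixed chain of centered rectangles that exhausts $\mathbb Z^2$. His argument applies in all dimensions and to both systems. One cuts the frequency lattice along the path of the corners of the boxes and splits $f=g_1+\cdots+g_d$ accordingly. Then $S_Qf$ is a sum of one-dimensional partial sums of the functions $g_i$. In $L^2$ the splitting costs nothing, but for $p\neq2$ the maps $f\mapsto g_i$ may be unbounded on $L^p$.

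Our main result is that the conclusion holds for every $p>1$ all the same.

\begin{thm}\label{thm:main}
	Let $d\geq1$ and $1<p<\infty$, and consider the trigonometric or the Walsh system. There is a constant $C_{p,d}$ such that for all boxes $Q_1\subset Q_2\subset\cdots$ and all $f\in L^p(\T^d)$,
	\[
		\big\|\sup_k|S_{Q_k}f|\big\|_p\leq C_{p,d}\|f\|_p.
	\]
	If $\cup_kQ_k=\mathbb J^d$, then $S_{Q_k}f\to f$ almost everywhere.
\end{thm}

Earlier results for $p<2$ concern special chains. For the trigonometric system, C.~Fefferman \cite{FeffermanConv} treated the dilates of a fixed polygon, and P.~Sj\"olin \cite{Sjolin1971} treated cubes, as well as rectangles one of whose sides runs through a lacunary sequence. N.~Antonov \cite{Antonov2009} allowed side lengths that are proportional up to bounded errors. For the Walsh system, convergence of the square sums is known for $p\geq2$, cf.\ the monographs \cite{SWS,Weisz}. To our knowledge, the range $1<p<2$ has remained open both for general chains in the trigonometric case and for squares in the Walsh case. Theorem~\ref{thm:main} settles both problems.

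We derive it from a distributional inequality that also covers several chains.

\begin{thm}\label{thm:distr}
	For each $d\geq1$ there are constants $c,C>0$ with the following property. Put
	\[
		\Phi_d(s)=\begin{cases}
			s^{-1}\log^{2d-1}(e/s),&0<s\leq1,\\
			\exp(-cs^{1/d}),&s>1.
		\end{cases}
	\]
	If $\mathscr Q$ is a union of $m$ chains and $\|f\|_\infty\leq1$, then
	\begin{equation}\label{eq:distr}
		\big|\{S^*_{\mathscr Q}f>s\log^{d-1}(em)\}\big|\leq C\,\Phi_d(s)\|f\|_1,\qquad s>0.
	\end{equation}
	Moreover, $\|S^*_{\mathscr Q}f\|_p\leq C_{p,d}\log^{d-1}(em)\|f\|_p$ for all $f\in L^p$ and $1<p<\infty$.
\end{thm}

\begin{cor}\label{cor:orlicz}
	Let $Q_1\subset Q_2\subset\cdots$ be boxes with $\cup_kQ_k=\mathbb J^d$. Then $S_{Q_k}f\to f$ almost everywhere whenever
	\[
		\int_{\T^d}|f|\,\log^{2d-1}(e+|f|)\,\log\log\log(100+|f|)<\infty.
	\]
\end{cor}

We do not claim that this class is optimal. For $d=1$ it is the class of N.~Antonov \cite{Antonov1996}, which has recently been enlarged to $L\log L$ for trigonometric series \cite{LlogL}. For trigonometric series over cubes, the exponent $2d-1$ can be lowered to $d$, see \cite{Antonov2004}.

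In the proof we keep the splitting $f=g_1+\cdots+g_d$, but we use the functions $g_i$ only to find out \emph{where} the sequence $(S_{Q_k}f(x))_k$ moves, and not to estimate its size. These places depend on $x$, and the point is to choose them simultaneously for all $x$ in a dyadic interval on a line parallel to an axis. For this we use a stopping procedure, which has a point in common with the work of J.~Gulgowski, A.~Kamont and M.~Passenbrunner \cite{GKP}. They showed that the stopping time arguments of martingale theory do not need functions that are constant on the atoms $A$ of a filtration, and that an inequality of the form
\begin{equation}\label{eq:remez}
	\big|\{x\in A:|u(x)|\geq c_1\|u\|_{L^\infty(A)}\}\big|\geq c_2|A|
\end{equation}
can take the place of measurability. An inequality of this form also holds for suitable differences $u$ of partial sums. Our stopping procedure selects pairs $(I,\omega)$ of a dyadic interval and a block of frequencies, and the variation norm Carleson theorem \cite{OSTTW,DoLacey} bounds their number polynomially. On each pair, an average of the sums $S_{Q_k}f$ is essentially a local singular integral of functions dominated by a $(d-1)$-dimensional maximal function. Hence it is large only on an exponentially small part of $I$, and we can use induction on $d$. Balancing a polynomial count against exponentially small exceptional sets is an idea from \cite{Carleson,Hunt1968}. Estimates outside exceptional sets also underlie the recent proof of Carleson's theorem in UMD spaces by F.~Di~Plinio \cite{DiPlinio}.

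Section~\ref{sec:examples} contains examples. In Section~\ref{sec:splitting} we recall the $L^2$-theory, and in Section~\ref{sec:pw} we prove some pointwise bounds. The stopping procedure is carried out in Section~\ref{sec:selection} and the local estimate in Section~\ref{sec:local}. Section~\ref{sec:goodlambda} combines the two, and Section~\ref{sec:proofs} completes the proofs of the results above. Sections~\ref{sec:variation} and \ref{sec:polytopes} extend Theorem~\ref{thm:main} to variation norms and to polytopes.

\section{Examples}\label{sec:examples}
The following examples explain the scope of the results and are not used in the proofs.

\begin{example}
	Consider the trigonometric system and $Q_k=[-k,k]\times[-k^2,k^2]$. With $\Delta=\{j:|j_2|\leq j_1^2\}$, the classical splitting reads
	\[
		\charfun_{Q_k}=\charfun_{\{|j_1|\leq k\}}\charfun_\Delta+\charfun_{\{|j_2|\leq k^2\}}\charfun_{\Delta^c}.
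	\]
	The boundary of $\Delta$ is curved. By rescaling and the argument of \cite{FeffermanBall}, $\charfun_\Delta$ is not an $L^p$-multiplier for $p\neq2$. Still, $S_{Q_k}f\to f$ almost everywhere for $f\in L^p$, $p>1$.
\end{example}

\begin{example}
	For the squares $Q_k=[0,k)^2$, the splitting involves the projection onto the frequencies $\{j_1<j_2\}$. In the trigonometric case this is a Riesz projection up to a linear change of variables. The Walsh system behaves differently: D.~Harris \cite{Harris} showed that the theorem on polygonal sums from \cite{FeffermanConv} fails for Walsh series if $p<2$. By Theorem~\ref{thm:main}, it remains true for squares and cubes.
\end{example}

\begin{example}
	The rectangles $[-n_1,n_1]\times[-n_2,n_2]$ with $1\leq n_1,n_2\leq m$ form a union $\mathscr Q$ of $m$ chains. Let $f(x)=\exp(2\pi i\mu x_1x_2)$, where $\mu$ is a suitable constant multiple of $m$. The calculation in \cite{FeffermanDiv} shows that for large $m$ we have $S^*_{\mathscr Q}f\geq c\log m$ on a set of measure at least $c$, with an absolute constant $c>0$. Thus the dependence on $m$ in Theorem~\ref{thm:distr} is sharp for double trigonometric series. Adding up the estimates for the individual chains would only give $m^{1/p}$.
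\end{example}

\section{The splitting in $L^2$}\label{sec:splitting}
We write $A\lesssim B$ if $A\leq CB$ with a constant $C$ that depends only on $d$. For $v\in\mathbb R$, let $\|v\|$ be the distance from $v$ to $\mathbb Z$. For an arc $J\subset\T$, let $3J$ be the concentric arc of length $\min(3|J|,1)$. By $M$ we denote the uncentered Hardy--Littlewood maximal operator on $\T$, and by $M_i$ its action in the $i$-th variable. The $r$-variation of a sequence $(c_n)$ is
\[
	V_r(c_n)=\sup_{n_0<n_1<\cdots<n_L}\Big(\sum_{l=1}^L|c_{n_l}-c_{n_{l-1}}|^r\Big)^{1/r}.
\]

For $n\geq0$, let $P_n$ be the orthoprojector in $L^2(\T)$ onto the closed span of $\{\chi_j:j\in\mathbb J,\ j<n\}$. In the trigonometric case, $P_n$ is a modulated Riesz projection, and for almost every $x$ outside the support of $h$,
\begin{equation}\label{eq:kernel}
	P_nh(x)=\int_\T\kappa(x-y)\chi_n(x-y)h(y)\dif y,\qquad\kappa(v)=\frac1{e^{2\pi iv}-1}.
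\end{equation}
Note that $|\kappa(v)|\lesssim\|v\|^{-1}$ and $|\kappa'(v)|\lesssim\|v\|^{-2}$. In the Walsh case we have Paley's formula (see \cite{SWS})
\begin{equation}\label{eq:paley}
	P_nh=\chi_n\sum_{k\geq0}n_k(\mathbb E_{k+1}-\mathbb E_k)(\chi_nh),
\end{equation}
where $n=\sum_kn_k2^k$ with $n_k\in\{0,1\}$, and $\mathbb E_k$ averages over the dyadic intervals of length $2^{-k}$. By the theorems of Kolmogorov on conjugate functions and of Burkholder on martingale transforms, $P_n$ is of weak type $(1,1)$ uniformly in $n$ in both cases.

Fix a positive integer $K$. None of our constants will depend on it. Let $\mathscr P^d$ be the span of the functions $\chi_j$ with $j\in[0,2^K)^d$. The only deep result that we use is the following one.

\begin{thm}[\cite{OSTTW} for the trigonometric system, \cite{DoLacey} for the Walsh system]\label{thm:varcarleson}
	For $r>2$ and $g\in\mathscr P^1$ we have $\|V_r(P_ng:0\leq n\leq2^K)\|_2\leq C_r\|g\|_2$.
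\end{thm}

Let $P_n^i$ denote $P_n$ acting in the $i$-th variable, and put $P_\xi=P^1_{\xi_1}\cdots P^d_{\xi_d}$. A \emph{staircase} is a sequence $\xi(0),\ldots,\xi(d2^K)$ in $\mathbb Z^d$ that leads from $0$ to $(2^K,\ldots,2^K)$, each step increasing one coordinate by one. Every subset of $\{0,\ldots,2^K\}^d$ that is totally ordered coordinatewise lies on a staircase.

Given a staircase and $f\in\mathscr P^d$, put $F_t=P_{\xi(t)}f$, so that $F_0=0$. For $1\leq n\leq2^K$, let $t_i(n)$ be the first $t$ with $\xi_i(t)=n$, and define
\begin{equation}\label{eq:hg}
\begin{aligned}
	h_{i,n}&=\prod_{l\neq i}P^l_{\xi_l(t_i(n))}f,&\qquad g_i&=\sum_{n=1}^{2^K}(P_n^i-P_{n-1}^i)h_{i,n},\\
	H_i&=\max_n|h_{i,n}|,& W_i&=H_i+V_3(h_{i,n}:1\leq n\leq2^K).
\end{aligned}
\end{equation}
If $d=1$, then $h_{1,n}=f$. By definition,
\begin{equation}\label{eq:Fh}
	F_{t_i(n)}=P_n^ih_{i,n}.
\end{equation}
The next lemma is the splitting from \cite{Tevzadze,FeffermanConv}.

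\begin{lem}\label{lem:splitting}
	We have
	\begin{equation}\label{eq:splitting}
		F_t=\sum_{i=1}^dP^i_{\xi_i(t)}g_i,\qquad\sum_{i=1}^d\|g_i\|_2^2=\|f\|_2^2.
	\end{equation}
	Moreover, $\|V_r(F_t)\|_2\leq C_{r,d}\|f\|_2$ for $r>2$, and $\|W_i\|_2\lesssim\|f\|_2$ for each $i$.
\end{lem}
\begin{proof}
	Each $t\geq1$ equals $t_i(n)$ for exactly one pair $(i,n)$, and then $F_t-F_{t-1}=(P_n^i-P^i_{n-1})h_{i,n}$. These differences are pairwise orthogonal and add up to $f$. Since $t_i(n)\leq t$ if and only if $n\leq\xi_i(t)$, we obtain \eqref{eq:splitting}. The bound for $V_r(F_t)$ follows by applying Theorem~\ref{thm:varcarleson} to $g_i$ in the $i$-th variable.

	If $d=1$, then $W_1=|f|$. If $d\geq2$, the points $(\xi_l(t_i(n)))_{l\neq i}$ are nondecreasing in $n$ and thus lie on a staircase in dimension $d-1$. For fixed $x_i$, the function $W_i$ is at most twice the $3$-variation of the partial sums along that staircase, which we have just estimated.
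\end{proof}

\section{Pointwise bounds on dyadic intervals}\label{sec:pw}
In Sections~\ref{sec:pw}--\ref{sec:local} all functions depend on one variable. A \emph{block} is a set of integers of the form $\omega=[l2^k,(l+1)2^k)$ with integers $k,l\geq0$. We write $|\omega|=2^k$ and denote by $\widehat\omega$ the block of size $2^{k+1}$ that contains $\omega$.

\begin{lem}\label{lem:remez}
	There is an absolute constant $C_0\geq1$ with the following property. If the spectrum of $u$ lies in a block $\omega$ and $I$ is a dyadic interval with $|I||\omega|\leq1$, then
	\[
		\big||u(x)|-|u(x')|\big|\leq C_0|I||\omega|\,Mu(x),\qquad x,x'\in I.
	\]
\end{lem}
\begin{proof}
	Write $\omega=[a,a+L)$ and $u=\chi_av$, where $v$ has its spectrum in $[0,L)$. In the Walsh case, $v$ is constant on $I$. In the trigonometric case, fix $\theta\in C_c^\infty(\mathbb R)$ with $\theta=1$ on $[0,1]$. Then $v=v*\Theta$ with $\Theta=\sum_j\theta(j/L)\chi_j$, and Poisson summation gives $|\Theta'(y)|\lesssim L^2(1+L\|y\|)^{-2}$. Since $|I|\leq1/L$, it follows that $|v'|\lesssim L\,Mu(x)$ on $I$.
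\end{proof}

In particular, if the right-hand side is at most $|u(x)|/2$ at one point $x\in I$, then $u$ satisfies \eqref{eq:remez} on $I$ with $c_1=1/3$ and $c_2=1$.

\begin{lem}\label{lem:offsupport}
	If $J$ is a dyadic interval and $\varphi\in L^2$ vanishes on $3J$, then
	\[
		\|P_n\varphi\|_{L^\infty(J)}\lesssim\frac1{|J|}\int_J\big(|P_n\varphi|+M\varphi\big),\qquad n\geq0.
	\]
\end{lem}
\begin{proof}
	In the Walsh case, $|P_n\varphi|$ is constant on $J$ by \eqref{eq:paley}. In the trigonometric case, \eqref{eq:kernel} gives $|P_n\varphi(x)|=|\int\kappa(x-y)\overline{\chi_n(y)}\varphi(y)\dif y|$ on $J$. For $x,x'\in J$ and $y\notin3J$ we have $|\kappa(x-y)-\kappa(x'-y)|\lesssim|J|\,\|x'-y\|^{-2}$. Hence $|P_n\varphi(x)|\lesssim|P_n\varphi(x')|+M\varphi(x')$, and we average over $x'\in J$.
\end{proof}

We also need the discrete form of the classical decay of the Fourier coefficients of functions with bounded $3$-variation.

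\begin{lem}\label{lem:decay}
	Let $c_1,\ldots,c_L\in\mathbb C$ and $L\|v\|\geq1$. Then
	\[
		\Big|\frac1L\sum_{n=1}^Lc_ne^{2\pi inv}\Big|\lesssim(L\|v\|)^{-1/3}\big(\max_n|c_n|+V_3(c_n)\big).
	\]
\end{lem}
\begin{proof}
	Choose an integer $q$ with $1/4\leq q\|v\|\leq1/2$. Then $|1-e^{2\pi iqv}|\geq1$ and $q\leq L/2$. Multiplying the sum by $1-e^{2\pi iqv}$, we get
	\[
		\Big|\sum_{n=1}^Lc_ne^{2\pi inv}\Big|\leq\sum_{n=q+1}^L|c_n-c_{n-q}|+2q\max_n|c_n|.
	\]
	By H\"older's inequality in each residue class modulo $q$, the sum on the right is at most $q(L/q)^{2/3}V_3(c_n)$. Now use $q/L\leq(L\|v\|)^{-1}\leq1$.
\end{proof}

\section{Selection of tiles}\label{sec:selection}
Fix $\lambda>0$ and $N\geq2$, and let $\varepsilon$ be the largest number of the form $2^{-k}$ with $\varepsilon\leq(4C_0N)^{-1}$. A \emph{tile} is a pair $(I,\omega)$ of a dyadic interval $I\subset\T$ and a block $\omega\subset[0,2^K)$ with $|I||\omega|=\varepsilon$. There are finitely many tiles. We now select few of them in such a way that every range of frequencies over which the partial sums of a given function move contains a selected block.

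\begin{prop}\label{prop:selection}
	Let $g\in\mathscr P^1$, put $G=V_3(P_ng:0\leq n\leq2^K)$, and let $Y=\{MG\leq N\lambda\}$. There is a family $\mathscr T$ of tiles with the following properties.
	\begin{enumerate}
		\item If $x\in Y$, $0\leq a<b\leq2^K$ and $|P_bg(x)-P_ag(x)|>2\lambda$, then there is $(I,\omega)\in\mathscr T$ with $x\in I$ and $\omega\subset[a,b)$.
		\item $\sum_{(I,\omega)\in\mathscr T}|I|\lesssim N^3\lambda^{-2}\|g\|_2^2$.
	\end{enumerate}
\end{prop}
\begin{proof}
	We go through the tiles in order of nondecreasing $|\omega|$, that is, from long intervals $I$ to short ones. The tile $(I,\omega)$ is selected if there are a point $x\in I\cap Y$ and an interval of integers $\Omega\subset[0,2^K)$ with $\omega\subset\Omega\subsetneq\widehat\omega$ such that
	\begin{enumerate}
		\item[(a)] $|S_\Omega g(x)|>\lambda$,
		\item[(b)] no previously selected tile $(I',\omega')$ satisfies $I'\supset I$ and $\omega'\subset\Omega$.
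	\end{enumerate}
	For each selected tile we fix one such $\Omega$ and call it the \emph{witness} of the tile. Let $\mathscr T$ be the family of selected tiles.

	Since $|S_\Omega g|\leq G$, we have $M(S_\Omega g)(x)\leq N\lambda$ at the point $x$ in (a). Lemma~\ref{lem:remez}, applied to the block $\widehat\omega$, shows that the witness satisfies
	\begin{equation}\label{eq:witness}
		|S_\Omega g|>\lambda-2C_0\varepsilon N\lambda\geq\lambda/2\qquad\text{on all of }I.
	\end{equation}

	\textsc{Part I: } We prove (1). Let $c$ be the integer in $[a,b]$ that is divisible by the highest power of two, where $c=0$ if $a=0$. One of the intervals $[a,c)$ and $[c,b)$, call it $\Omega$, satisfies $|S_\Omega g(x)|>\lambda$. Define $k$ by $2^k\leq\operatorname{card}\Omega<2^{k+1}$.

	We claim that $2^{k+1}$ divides $c$. Otherwise $c$ is an odd multiple of $2^l$ for some $l\leq k$. Then one of the numbers $c\pm2^l$ lies in $[a,b]$ and is divisible by $2^{l+1}$, contrary to the choice of $c$.

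	Consequently, the block $\omega\subset\Omega$ of size $2^k$ with endpoint $c$ satisfies $\Omega\subsetneq\widehat\omega$. Let $(I,\omega)$ be the tile with $x\in I$. If (b) holds for this tile and $\Omega$, the tile is selected. If (b) fails, an earlier selected tile has the required properties.

	\textsc{Part II: } We prove (2). Put $\nu=\sum_{(I,\omega)\in\mathscr T}\charfun_I$. Fix $y\in\T$ and consider the $\nu(y)$ selected tiles whose interval contains $y$. The witness $\Omega$ of one of them, say $(I,\omega)$, does not contain the block $\omega'$ of another one, say $(I',\omega')$. Indeed, if $(I',\omega')$ was selected earlier, then $I'\supset I$ and this is (b). If it was selected later, then $|\omega'|\geq|\omega|$. In that case $\omega\cup\omega'\subset\Omega\subsetneq\widehat\omega$ would force $\omega'=\omega$, and hence $I'=I$.

	In particular, the blocks of these tiles are pairwise disjoint. Number them from left to right as $\omega_1,\omega_2,\ldots$, and let $\Omega_1,\Omega_2,\ldots$ be their witnesses. As $\Omega_l$ is an interval that contains $\omega_l$ but neither $\omega_{l-1}$ nor $\omega_{l+1}$,
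	\[
		\max\Omega_l<\max\omega_{l+1}<\min\omega_{l+2}<\min\Omega_{l+3}.
	\]
	Thus $\Omega_1,\Omega_4,\Omega_7,\ldots$ are pairwise disjoint, and \eqref{eq:witness} yields
	\begin{equation}\label{eq:count}
		\nu(y)\leq3\big(2G(y)/\lambda\big)^3,\qquad y\in\T.
	\end{equation}

	Suppose that $\nu(y)>0$. Then $G(y)>\lambda/2$ by \eqref{eq:witness}. Moreover, the shortest selected interval containing $y$ also contains a point $x\in Y$, so that $\nu(y)\leq\nu(x)$. Since $G$ is continuous from the right, $G(x)\leq MG(x)\leq N\lambda$, and \eqref{eq:count} gives $\nu(x)\leq24N^3$. Therefore, by Theorem~\ref{thm:varcarleson},
	\[
		\sum_{(I,\omega)\in\mathscr T}|I|=\int_\T\nu\leq24N^3\,|\{G>\lambda/2\}|\lesssim N^3\lambda^{-2}\|g\|_2^2.\qedhere
	\]
\end{proof}

\section{An estimate for averages over a tile}\label{sec:local}
We keep $\lambda$ and $N$ fixed. Let $h_1,\ldots,h_{2^K}\in\mathscr P^1$ be arbitrary, and put $H=\max_n|h_n|$ and $W=H+V_3(h_n)$. For a block $\omega=[a,b)\subset[0,2^K)$ define
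\begin{equation}\label{eq:average}
	A_\omega=\sum_{a<n\leq b}\pi_nP_nh_n,
\end{equation}
where $\pi_n=1/|\omega|$ in the trigonometric case, while $\pi_b=1$ and $\pi_n=0$ for $n\neq b$ in the Walsh case. In both cases, \eqref{eq:average} is a convex combination.

\begin{prop}\label{prop:local}
	There is an absolute constant $C_1$ such that for every tile $(I,\omega)$,
	\[
		\big|\{x\in I:|A_\omega(x)|>C_1\lambda\log N,\ MH(x)\leq\lambda,\ MW(x)\leq N\lambda\}\big|\leq N^{-5}|I|.
	\]
\end{prop}

The first part of the proof shows that the averaging makes the sum local. The second part is a local form of R.~Hunt's estimate for the conjugate function \cite{Hunt1972} (see also \cite{Karagulyan}), which we prove by duality.

\begin{proof}
	In the Walsh case, let $I^*$ be the dyadic interval of length $1/|\omega|$ that contains $I$. In the trigonometric case, let $I^*$ be the arc concentric with $I$ of length $\min(4N^3/|\omega|,1)$. In both cases $|I^*|\lesssim N^4|I|$. Write $A_\omega=A'+A''$ with
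	\[
		A'=\sum_{a<n\leq b}\pi_nP_n(h_n\charfun_{I^*}),\qquad A''=\sum_{a<n\leq b}\pi_nP_n(h_n\charfun_{\T\setminus I^*}).
	\]

	\textsc{Part I: } We show that
	\begin{equation}\label{eq:far}
		|A''|\lesssim N^{-1}MW\qquad\text{a.e. on }I.
	\end{equation}
	In the Walsh case, $b$ is a multiple of $|\omega|$. By \eqref{eq:paley}, $P_b$ commutes with multiplication by $\charfun_{I^*}$, so $A''=0$ on $I$. In the trigonometric case, we have $\|x-y\|\geq R:=N^3/|\omega|$ for $x\in I$ and $y\notin I^*$. Thus, by \eqref{eq:kernel} and Lemma~\ref{lem:decay},
	\begin{align*}
		|A''(x)|&\leq\int_{\T\setminus I^*}|\kappa(x-y)|\,\Big|\frac1{|\omega|}\sum_{a<n\leq b}\chi_n(x-y)h_n(y)\Big|\dif y\\
		&\lesssim|\omega|^{-1/3}\int_{\|x-y\|\geq R}\frac{W(y)}{\|x-y\|^{4/3}}\dif y\lesssim(|\omega|R)^{-1/3}MW(x),
	\end{align*}
	which is \eqref{eq:far}.

	\textsc{Part II: } We show that, with an absolute constant $c>0$,
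	\begin{equation}\label{eq:near}
		\big|\{x\in I:|A'(x)|>\tau\lambda,\ MH(x)\leq\lambda\}\big|\leq e^{1-c\tau}|I^*|,\qquad\tau>0.
	\end{equation}
	Let $B$ be a compact subset of this set with $|B|>0$, and put $\varphi=\charfun_BA'/|A'|$. Since the operators $P_n$ are self-adjoint,
	\begin{equation}\label{eq:dual}
		\tau\lambda|B|\leq\langle A',\varphi\rangle\leq\max_n\int_{I^*}H|P_n\varphi|.
	\end{equation}

	The maximal dyadic intervals $J$ with $3J\cap B=\emptyset$ form a partition of $\T\setminus B$. By maximality, each of them lies in an arc of length at most $6|J|$ that meets $B$. Hence $\int_JH\leq6\lambda|J|$, and Lemma~\ref{lem:offsupport} gives
	\[
		\int_JH|P_n\varphi|\lesssim\lambda\int_J\big(|P_n\varphi|+M\varphi\big).
	\]
	If $J$ meets $I^*$, then $|J|\leq|I^*|$, since otherwise $3J\supset I^*\supset B$. Such an interval therefore lies in $3I^*$. Furthermore, $H\leq\lambda$ a.e.\ on $B$. With $u=|P_n\varphi|+M\varphi$ we conclude that $\int_{I^*}H|P_n\varphi|\lesssim\lambda\int_{3I^*}u$.

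	The operators $P_n$ and $M$ are of weak type $(1,1)$ and bounded on $L^2$, so $|\{u>s\}|\lesssim|B|\min(s^{-1},s^{-2})$. It follows that
	\[
		\int_{3I^*}u\lesssim\int_0^\infty\min\Big(|I^*|,\frac{|B|}s,\frac{|B|}{s^2}\Big)\dif s\lesssim|B|\log\frac{e|I^*|}{|B|}.
	\]
	Together with \eqref{eq:dual}, this gives $\tau\lesssim\log(e|I^*|/|B|)$. Now \eqref{eq:near} follows from the inner regularity of Lebesgue measure.

	Finally, take $\tau=C\log N$. As $N\geq2$ and $|I^*|\lesssim N^4|I|$, the right-hand side of \eqref{eq:near} is at most $N^{-5}|I|$ if the absolute constant $C$ is large enough. By \eqref{eq:far}, we have $|A''|\lesssim\lambda$ a.e.\ on $I\cap\{MW\leq N\lambda\}$. This proves the proposition.
\end{proof}

\section{A good-$\lambda$ inequality along a staircase}\label{sec:goodlambda}
We return to $\T^d$ and to the notation of Section~\ref{sec:splitting}.

\begin{thm}\label{thm:goodlambda}
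	There is a constant $C_2$, depending only on $d$, such that for every staircase, every $f\in\mathscr P^d$, and all $\lambda>0$ and $N\geq2$,
	\[
		\Big|\Big\{\max_t|F_t|>C_2\lambda\log N,\ \max_iM_iH_i\leq\lambda\Big\}\Big|\lesssim N^{-2}\lambda^{-2}\|f\|_2^2.
	\]
\end{thm}
\begin{proof}
	Put $C_2=C_1+4d$, so that $C_2\log N\geq C_1\log N+2d$. Let $G_i=V_3(P_n^ig_i:0\leq n\leq2^K)$ and
	\[
		E=\bigcup_{i=1}^d\big(\{M_iG_i>N\lambda\}\cup\{M_iW_i>N\lambda\}\big).
	\]
	By Theorem~\ref{thm:varcarleson} and Lemma~\ref{lem:splitting}, $|E|\lesssim N^{-2}\lambda^{-2}\|f\|_2^2$. Let $Z$ be the part of the set in the theorem that lies outside $E$.

	Take $x\in Z$ and choose $t$ with
	\begin{equation}\label{eq:large}
		|F_t(x)|>(C_1\log N+2d)\lambda.
	\end{equation}
	Since $F_0=0$, there is a largest $s<t$ with $|F_t(x)-F_s(x)|>2d\lambda$. By \eqref{eq:splitting}, there is an index $i$ such that $a=\xi_i(s)$ and $b=\xi_i(t)$ satisfy
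	\begin{equation}\label{eq:moves}
		|P_b^ig_i(x)-P_a^ig_i(x)|>2\lambda.
	\end{equation}
	If $a<n\leq b$, then $s<t_i(n)\leq t$. Therefore \eqref{eq:Fh} and the maximality of $s$ imply
	\begin{equation}\label{eq:stays}
		|P_n^ih_{i,n}(x)-F_t(x)|\leq2d\lambda,\qquad a<n\leq b.
	\end{equation}
	Thus $Z=Z_1\cup\cdots\cup Z_d$, where $Z_i$ is the measurable set of those $x\in Z$ for which \eqref{eq:large}--\eqref{eq:stays} hold with some $t$ and some $0\leq a<b\leq2^K$.

	Fix $i$, and fix all variables except $x_i$. Then $g_i$ and $h_{i,n}$ become elements of $\mathscr P^1$. Let $\mathscr T$ be the family that Proposition~\ref{prop:selection} associates with $g_i$, and form the averages \eqref{eq:average} with the functions $h_{i,n}$. Suppose that $x\in Z_i$. Since $x\notin E$, inequality \eqref{eq:moves} yields a tile $(I,\omega)\in\mathscr T$ with $x_i\in I$ and $\omega\subset[a,b)$. The number $A_\omega(x_i)$ is a convex combination of numbers $P_n^ih_{i,n}(x)$ with $a<n\leq b$. By \eqref{eq:large} and \eqref{eq:stays},
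	\[
		|A_\omega(x_i)|>C_1\lambda\log N.
	\]
	We also have $M_iH_i(x)\leq\lambda$ and $M_iW_i(x)\leq N\lambda$. Hence $x_i$ belongs to the set estimated in Proposition~\ref{prop:local}, and the section of $Z_i$ has measure at most
	\[
		N^{-5}\sum_{(I,\omega)\in\mathscr T}|I|\lesssim N^{-2}\lambda^{-2}\int_\T|g_i|^2\dif x_i.
	\]
	It remains to integrate over the other variables, to sum over $i$, and to use \eqref{eq:splitting}.
\end{proof}

\section{Maximal inequalities and convergence}\label{sec:proofs}
\begin{proof}[Proof of Theorem~\ref{thm:distr}]
	We prove \eqref{eq:distr} by induction on $d$. Observe that a constant factor in the level $s\log^{d-1}(em)$ can be absorbed by changing $c$ and $C$.

	\textsc{Part I: } We reduce the problem to staircases. By monotone convergence, we may assume that $\mathscr Q$ is finite. The Fej\'er means of $f$, or its dyadic averages in the Walsh case, converge to $f$ in $L^1$ and increase neither $\|f\|_1$ nor $\|f\|_\infty$. So we may assume that $f$ is a polynomial. In the trigonometric case we multiply $f$ by a character and translate $\mathscr Q$ accordingly. Then $f\in\mathscr P^d$ for some $K$.

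	Write the boxes as $\prod_i[a_i,b_i)$ and replace each endpoint by the nearest point of $[0,2^K]$. This does not change $S_Qf$. Along an increasing chain, $b_i$ and $2^K-a_i$ are nondecreasing. For $0\leq j<2^K$ we have
	\begin{equation}\label{eq:corners}
		\charfun_{[a_i,b_i)}(j)=\charfun_{\{j<b_i\}}+\charfun_{\{2^K-1-j<2^K-a_i\}}-\charfun_{\{j<2^K\}}.
	\end{equation}
	The reflection $j\mapsto2^K-1-j$ is induced by the map $u(x)\mapsto\chi_{2^K-1}(x)u(-x)$ in the trigonometric case and by $u\mapsto\chi_{2^K-1}u$ in the Walsh case. Both maps preserve $\mathscr P^1$ and the distribution of $|u|$. Multiplying the identities \eqref{eq:corners} over $i$ gives $3^d$ terms. Each of them is, up to sign and such reflections, an operator $P_\xi$ with $\xi$ nondecreasing along each chain. Hence it suffices to prove \eqref{eq:distr} for
	\[
		P^*f=\max_{\xi\in\Gamma}|P_\xi f|
	\]
	in place of $S^*_{\mathscr Q}f$, where $\Gamma$ is a union of $m$ staircases. If $d=1$ there is only one staircase, and we take $m=1$.

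	\textsc{Part II: } Put $\ell=\log(em)$, let $\mu>0$, and set $\lambda=2\ell^{d-2}\mu$, so that $\lambda\geq\mu$. Let $H_i^*$ be the maximum of the functions $H_i$ from \eqref{eq:hg} over the $m$ staircases. We claim that
	\begin{equation}\label{eq:induction}
		|\{M_iH_i^*>\lambda\}|\lesssim\frac1\lambda\int_{\T^d}\big(H_i^*-\lambda/2\big)_+\lesssim\frac{\Psi(\mu)}\mu\|f\|_1,
	\end{equation}
	where $\Psi=\charfun_{(0,1)}$ if $d=1$, and $\Psi(\mu)=\int_\mu^\infty\Phi_{d-1}(s)\dif s$ if $d\geq2$. The first inequality follows from the weak type $(1,1)$ of $M$. The second one is clear for $d=1$, since then $H_1^*=|f|\leq1$. If $d\geq2$ and $x_i$ is fixed, $H_i^*$ is a maximal function of $f$ in the remaining variables with respect to a union of $m$ chains. We apply the induction hypothesis and integrate over the levels and over $x_i$.

	Now let $\sigma\geq1$ and apply Theorem~\ref{thm:goodlambda} to each staircase with $N=me^\sigma$. We have $\log N\leq\ell\sigma$, $mN^{-2}\leq e^{-2\sigma}$ and $\|f\|_2^2\leq\|f\|_1$. Together with \eqref{eq:induction}, this yields
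	\begin{equation}\label{eq:recursion}
		\big|\{P^*f>2C_2\ell^{d-1}\sigma\mu\}\big|\lesssim\Big(\frac{\Psi(\mu)}\mu+\frac{e^{-2\sigma}}{\mu^2}\Big)\|f\|_1.
	\end{equation}
	Given $s>0$, we choose $\sigma$ as follows and put $\mu=s/\sigma$.

	\textsc{Case 1: } $s\leq1$. Take $\sigma=\log(e/s)$. Then $\Psi(\mu)\lesssim\log^{2d-2}(e/\mu)\lesssim\sigma^{2d-2}$. The bracket in \eqref{eq:recursion} is thus $\lesssim s^{-1}\sigma^{2d-1}+\sigma^2\lesssim\Phi_d(s)$.

	\textsc{Case 2: } $s>1$. Take $\sigma=s^{1/d}$, so that $\mu=\sigma^{d-1}\geq1$. Then $\Psi(\mu)=0$ if $d=1$, and $\Psi(\mu)\lesssim e^{-c'\sigma}$ with some $c'=c'(d)>0$ if $d\geq2$. The bracket is again $\lesssim\Phi_d(s)$ for a suitable $c$.

	This proves \eqref{eq:distr}.

	\textsc{Part III: } For every $1<q<\infty$ we have $\Phi_d(s)\leq C_{q,d}s^{-q}$. By \eqref{eq:distr}, the operator $S^*_{\mathscr Q}$ is therefore of restricted weak type $(q,q)$ with constant $C_{q,d}\log^{d-1}(em)$. For finite $\mathscr Q$ we apply the interpolation theorem of E.~Stein and G.~Weiss \cite{SteinWeiss} to the linear operators $f\mapsto S_{Q(x)}f(x)$, where $x\mapsto Q(x)\in\mathscr Q$ is measurable. This gives the $L^p$-bound, and the case of infinite $\mathscr Q$ follows by monotone convergence.
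\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	The inequality is the case $m=1$ of Theorem~\ref{thm:distr}. If the boxes exhaust $\mathbb J^d$, then $S_{Q_k}f=f$ for every polynomial $f$ and large $k$. Since polynomials are dense in $L^p$, the maximal inequality implies almost everywhere convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orlicz}]
	We use the doubly exponential levels of \cite{Antonov1996}. Write $S^*f=\sup_k|S_{Q_k}f|$ and $\alpha_l=\exp(e^l)$. For $l\geq3$ put
	\[
		f_l=f\charfun_{\{\alpha_{l-1}<|f|\leq\alpha_l\}},\qquad\beta_l=e^{(2d-1)l}\|f_l\|_1.
	\]
	By assumption, $\sum_l\beta_l\log l<\infty$. Applying \eqref{eq:distr} to $f_l/\alpha_l$ gives $|\{S^*f_l>s\}|\lesssim\beta_l/s$ for $l^{-2}\leq s\leq1$. Consequently,
	\[
		\int_{\T^d}\min(S^*f_l,1)\lesssim l^{-2}+\beta_l\log l,
	\]
	and so $\sum_lS^*f_l<\infty$ almost everywhere. For every $L\geq3$, the function $f-\sum_{l>L}f_l$ is bounded. By Theorem~\ref{thm:main},
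	\[
		\limsup_k|S_{Q_k}f-f|\leq\sum_{l>L}\big(S^*f_l+|f_l|\big)\qquad\text{a.e.},
	\]
	and the right-hand side tends to zero almost everywhere as $L\to\infty$.
\end{proof}

\section{Variation of the partial sums}\label{sec:variation}
Put $p'=p/(p-1)$. For the trigonometric system and $p\leq2$, the range of $r$ in the next result is optimal already if $d=1$, see \cite{OSTTW}.

\begin{cor}
	Let $1<p<\infty$ and $r>\max(p,p')$. For both systems, all boxes $Q_1\subset Q_2\subset\cdots$ and all $f\in L^p(\T^d)$,
	\[
		\|V_r(S_{Q_k}f)\|_p\leq C_{p,r,d}\|f\|_p.
	\]
\end{cor}
\begin{proof}
	We may assume that the sequence of boxes is finite. For $p=2$ it suffices to consider polynomials, and the claim follows from \eqref{eq:corners} and Lemma~\ref{lem:splitting}. For $p\neq2$, fix measurable indices $k_0(x)\leq\cdots\leq k_L(x)$ and consider the linear operator
	\[
		f\mapsto\big(S_{Q_{k_l(x)}}f(x)-S_{Q_{k_{l-1}(x)}}f(x)\big)_{l=1}^L.
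	\]
	It maps $L^2$ to $L^2(\ell^\rho)$ for $\rho>2$, and by Theorem~\ref{thm:main} it maps $L^q$ to $L^q(\ell^\infty)$ for $1<q<\infty$, with bounds independent of the indices. By complex interpolation it maps $L^p$ to $L^p(\ell^{\rho/\vartheta})$, where $1/p=\vartheta/2+(1-\vartheta)/q$. Let $\rho\to2$, and let $q\to1$ if $p<2$ and $q\to\infty$ if $p>2$. Then $\rho/\vartheta\to\max(p,p')$, which proves the claim.
\end{proof}

\section{Non-rectangular partial sums}\label{sec:polytopes}
The theorem of \cite{FeffermanConv} concerns the dilates of one polygon. For the trigonometric system, we can now allow the faces to move outwards independently of each other. By \cite{Harris}, there is no analogous statement for the Walsh system.

\begin{cor}
	Consider the trigonometric system. Let $v_1,\ldots,v_D\in\mathbb R^d$, and let $\Delta_1\subset\Delta_2\subset\cdots$ be nonempty bounded sets of the form
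	\[
		\Delta_k=\{u\in\mathbb R^d:u\cdot v_i\leq c_{i,k}\text{ for }i=1,\ldots,D\}.
	\]
	Then, for $1<p<\infty$ and $f\in L^p(\T^d)$,
	\[
		\big\|\sup_k|S_{\Delta_k\cap\mathbb Z^d}f|\big\|_p\leq C_{p,D}\|f\|_p.
	\]
	If $\cup_k\Delta_k=\mathbb R^d$, then $S_{\Delta_k\cap\mathbb Z^d}f\to f$ almost everywhere.
\end{cor}
\begin{proof}
	It suffices to prove the inequality for finitely many $k$ and for a polynomial $f$, whose spectrum we call $\Lambda$. Replacing $c_{i,k}$ by $\max_{u\in\Delta_k}u\cdot v_i$, we may assume that $c_{i,k}$ is nondecreasing in $k$.

	Since $\Lambda$ is finite, the sets $\Lambda\cap\Delta_k$ do not change if we first add the same small positive number to all $c_{i,k}$ and then replace the $v_i$ by sufficiently close rational vectors. Clearing denominators, we obtain $w_i\in\mathbb Z^d$ and integers $b_{i,k}$, nondecreasing in $k$, such that
	\[
		\Lambda\cap\Delta_k=\{j\in\Lambda:j\cdot w_i<b_{i,k}\text{ for }i=1,\ldots,D\}.
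	\]
	Let $a$ be an integer smaller than all $b_{i,k}$ and all $j\cdot w_i$ with $j\in\Lambda$, and put $Q_k=\prod_{i=1}^D[a,b_{i,k})$. For $x\in\T^d$, define the polynomial $f_x(y)=f(x+\sum_iy_iw_i)$ on $\T^D$. Then
	\[
		(S_{Q_k}f_x)(y)=(S_{\Delta_k\cap\mathbb Z^d}f)\Big(x+\sum_iy_iw_i\Big).
	\]
	We apply Theorem~\ref{thm:main} in dimension $D$ to $f_x$, take $p$-th powers and integrate over $x$.
\end{proof}

\end{document}
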